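\documentclass[a4paper]{amsart}
\usepackage{amssymb,enumerate}

\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ad}{\mathbf{A}}
\newcommand{\OK}{\mathcal{O}_K}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\ee}{\mathrm{e}}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\sh}{sh}

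\title[Rational points on complete intersections in Grassmannians]{Counting rational points on complete intersections in Grassmannians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Manin's conjecture is known for smooth complete intersections in projective space whose dimension is large in terms of the degrees. We prove it, with Peyre's constant and over every number field, for smooth complete intersections in the Grassmannian $\Gr(k,n)$, provided that $n$ is large in terms of $k$, the degrees and the degree of the field. More generally, we treat smooth zero loci of the vector bundles attached to polynomial representations of $\GL_k$. These include varieties of linear spaces on complete intersections.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $K$ be a number field of degree $d$. A point of the Grassmannian $\Gr(k,n)$ is the column space of an $n\times k$ matrix $u=(u_1,\dots,u_k)$ of rank $k$. Fix a representation $\rho:\GL_k\to\GL_R$ over $K$, with $R\ge1$, which has no trivial summand and whose matrix entries are polynomials of degree at most $D$. Then $\det\rho(g)=(\det g)^c$ for an integer $c\geq 1$. We study the subvariety $X\subseteq\Gr(k,n)$ given by
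\[F(u)=0,\]
where $F=(F_1,\dots,F_R)$ is a vector of polynomials over $K$ with
\begin{equation}\label{equivariance}
F(ug)=F(u)\rho(g)\qquad\text{for all }g\in\GL_k.
\end{equation}
Thus $X$ is the zero locus of a section of the vector bundle attached to $\rho$. We call $F$ \emph{nonsingular} if its Jacobian matrix has rank $R$ at every zero of rank $k$ over $\overline K$. This means that $X$ is smooth of codimension $R$. The main examples are as follows.
\begin{enumerate}[(a)]
\item For $\rho=\bigoplus_i\det^{d_i}$, we get the complete intersections of hypersurfaces of degrees $d_i$ in the Pl\"ucker embedding, and $c=\sum_i d_i$. The case $k=2$, $\rho=\det^2$ is that of quadratic line complexes.
\item Adding a summand $\Sym^2$ or $\bigwedge^2$ gives complete intersections in orthogonal or symplectic Grassmannians.
\item For $\rho=\bigoplus_i\Sym^{d_i}$, we get the varieties of $(k-1)$-planes on complete intersections in $\mathbb{P}^{n-1}$, and $c=\sum_i\binom{d_i+k-1}{k}$.
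\end{enumerate}

We normalize the absolute values $|\cdot|_v$ of $K$ by their effect on Haar measure. At a finite place $v$, let $\|u\|_v$ be the largest absolute value of a $k\times k$ minor of $u$. At an infinite place, let it be the Euclidean length of the vector of minors, raised to the power $[K_v:\R]$. The height of the point $x\in X(K)$ spanned by $u$ is
\[H(x)=\prod_v\|u\|_v.\]
For a dense open subset $U\subseteq X$, put
\[N_U(B)=|\{x\in U(K)\mid H(x)\le B\}|.\]
The anticanonical bundle of $X$ is $\mathcal{O}(n-c)$, and for large $n$ the Picard group is generated by $\mathcal{O}(1)$. The conjecture of Manin \cite{FMT} therefore predicts that, for suitable $U$, the quotient $N_U(B)/B^{n-c}$ has a limit. Its value was predicted by Peyre \cite{Peyre}.

Points of bounded height on the Grassmannian itself were counted by Schmidt \cite{Schmidt68} over $\Q$ and by Thunder \cite{Thunder} in general. For $k=1$, the variety $X$ is a complete intersection in projective space. There the conjecture follows, in large dimension, from the circle method of Birch \cite{Birch}. His work was extended to forms of differing degrees in \cite{Schmidt85,BHB}, and to number fields in \cite{Skinner,Loughran,FM}. Schindler \cite{Schindler} and Mignot \cite{Mignot} treated biprojective spaces and certain toric varieties as ambient spaces. In these applications of the circle method, one counts integral points on a torsor under a torus, as in the work of Schanuel \cite{Schanuel} and Salberger \cite{Salberger}.

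For $k\ge2$, theorems of Birch's type count the integral solutions of $F(u)=0$ in a cube. In example (c), this was studied in detail by Brandes \cite{Brandes14}. Such results give the Hasse principle, but they do not determine $N_U(B)$. The reason is that the space of lattices of rank $k$ is not compact, so the vectors in a reduced basis of a subspace of height $B$ can have very different lengths. These subspaces may even dominate the count. For instance, the variety of lines on the Fermat cubic in $\mathbb{P}^{n-1}_\Q$ is smooth, and has $c=6$. Yet the lines joining $(1,-1,0,\dots,0)$ to the points $(0,0,x_3,\dots,x_n)$ of the cubic already give $\gg B^{n-5}$ points of height at most $B$.

The closest earlier result that we know is due to Brandes \cite{Brandes21}. Working over $\Q$ and on suitable open subsets, she counts pairs of vectors of arbitrary relative sizes which span a line on a hypersurface. We prove the following.

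\begin{maintheorem}\label{main}
Assume that $F$ is nonsingular and that
\begin{equation}\label{nlarge}
n\ge(6dRD)^{(k+3)(D+2)}.
\end{equation}
Then there is a dense open subset $U\subseteq X$ such that
\[N_U(B)=\left(\frac{\tau(X(\Ad))}{n-c}+o(1)\right)B^{n-c}\qquad\text{as }B\to\infty.\]
Here $\Ad$ is the ring of adeles of $K$, and $\tau$ is the Tamagawa measure \eqref{tamagawa}. More generally, every continuous function $f$ on $X(\Ad)$ satisfies
\[\lim_{B\to\infty}\frac{1}{B^{n-c}}\sum_{\substack{x\in U(K)\\H(x)\le B}}f(x)=\frac1{n-c}\int_{X(\Ad)}f\,d\tau.\]
\end{maintheorem}

No genericity is assumed beyond smoothness. The bound \eqref{nlarge} is far from the conjectured range, and we have not tried to optimize it. The proof also shows that the shapes of the lattices $x\cap\OK^n$ are equidistributed, independently of the position of $x$ in $X(\Ad)$; see \eqref{joint}. For the full Grassmannian over $\Q$, the distribution of shapes was found by Schmidt \cite{Schmidt98}.

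\subsection{The expected constant}
Let $dx_v$ give volume $1$ to the ring of integers $\mathcal{O}_v$ if $v$ is finite. Let it be Lebesgue measure if $v$ is real, and twice Lebesgue measure if $v$ is complex. On a standard affine chart of $\Gr(k,n)$, the points are represented by matrices $\tilde y$ in which a fixed $k\times k$ submatrix is the identity and the remaining entries are the coordinates $y$. Let $\omega_y$ be the Leray form of the equations $F(\tilde y)=0$, that is, the quotient of $dy$ by $dF_1\wedge\dots\wedge dF_R$. The measures
\[\tau_v=\|\tilde y\|_v^{-(n-c)}|\omega_y|_v\]
glue to a measure on $X(K_v)$. This is Peyre's local measure for the anticanonical height $H^{n-c}$.

Let $\Delta_K$ be the discriminant of $K$, and $r_K$ the residue of $\zeta_K$ at $1$. Put $\epsilon_v=1-q_v^{-1}$ at a finite place with $q_v$ residue classes, and $\epsilon_v=1$ at an infinite place. By Lemma \ref{geometry} below, $X$ is a Fano variety with $\Pic X_{\overline K}=\Z\cdot\mathcal{O}(1)$. Its Tamagawa measure is therefore
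\begin{equation}\label{tamagawa}
\tau=r_K|\Delta_K|^{-\dim X/2}\prod_v\epsilon_v\tau_v,
\end{equation}
and the product converges absolutely \cite[Section 2]{Peyre}. Moreover, Peyre's factor $\alpha(X)$ equals $1/(n-c)$, and $H^1(K,\Pic X_{\overline K})=0$. Since $\tau$ has full support, Theorem \ref{main} shows that $X(K)$ is dense in $X(\Ad)$. So the constant in Theorem \ref{main} is the predicted one. It is positive exactly when $X$ has points in all completions of $K$.

\subsection{Further notation}
We may assume that $F$ has coefficients in the ring of integers $\OK$, and that $\rho$ maps diagonal matrices to diagonal matrices. Then $F_a$ is multihomogeneous in $u_1,\dots,u_k$, of some multidegree $\mu_a\in\Z_{\ge0}^k\setminus\{0\}$, and
\begin{equation}\label{weights}
\mu_1+\dots+\mu_R=(c,\dots,c),\qquad \max\{k,R\}\le ck\le RD.
\end{equation}
We put $\sigma=n-k+1-R$. By \eqref{nlarge} and \eqref{weights},
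\begin{equation}\label{sigmalarge}
\sigma\ge n/2,\qquad \sigma/4>R+k^2+ck.
\end{equation}

For a polynomial $G$, let $s(G)$ be the codimension of the affine variety $\{\nabla G=0\}$, with $s(G)=\infty$ if this variety is empty. Let $\bG=(G_a)$ be a family of forms with assigned positive degrees. We write $s(\bG)$ for the minimum of $s(\sum_a\gamma_aG_a)$, taken over all vectors $\gamma\neq0$ over the algebraic closure that are supported on indices of a single degree.

A fixed integral basis identifies $\OK^n$ with $\Z^{dn}$, and $|\cdot|$ denotes the maximum norm. We write $\ee(t)=\exp(2\pi it)$, and $\|t\|$ for the distance from $t\in\R$ to the nearest integer. Outside Section \ref{sec_aux}, implied constants may depend on $K$ and $F$.

\section{Lifting to the variety of frames}

Let $\cY$ be the affine scheme $\{F=0\}$ in $\Mat_{n\times k}$, and let $\cT\subseteq\cY$ be the open subset of matrices of rank $k$. The projection $\pi:\cT\to X$ is a torsor under $\GL_k$. In this section, we choose $U$ and turn weighted sums over $U(K)$ into sums over $\cT(K)$.

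\subsection{Singular loci}

\begin{lemma}\label{geometry}
Every nontrivial linear combination $G$ of $F_1,\dots,F_R$ over $\overline K$ satisfies $s(G)\ge\sigma$. The variety $X$ is geometrically integral and Fano, and $\Pic X_{\overline K}=\Z\cdot\mathcal{O}(1)$.
\end{lemma}

\begin{proof}
The matrices of rank less than $k$ form a variety $\mathcal D$ of codimension $n-k+1$. The locus where the Jacobian of $F$ has rank less than $R$ is empty or a cone, and its intersection with the $R$ hypersurfaces $F_a=0$ lies in $\mathcal D$. So its codimension is at least $\sigma$. It contains $\{\nabla G=0\}$, which proves the first assertion.

Every component of the cone $\cY_{\overline K}$ has codimension at most $R$, and hence meets $\cT$. Thus $\cY_{\overline K}$ is a complete intersection whose singular locus has codimension at least $\sigma\ge4$ in it. It is normal and connected, hence integral. By Grothendieck's theorem \cite[XI, Corollaire 3.14]{SGA2}, a local complete intersection ring that is regular in codimension $3$ is factorial. Applied at the vertex, this shows that the graded coordinate ring of $\cY_{\overline K}$ is factorial.

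It follows that $\cT_{\overline K}$ has trivial Picard group and only constant units. Every line bundle on $X_{\overline K}$ therefore comes from a character of $\GL_k$, so it is a power of $\mathcal{O}(1)$. By adjunction, the anticanonical bundle is $\mathcal{O}(n-c)$, which is ample.
\end{proof}

For bihomogeneous forms, the next inequality is due to Yamagishi \cite{Yamagishi}. We include a proof of the version we need.

\begin{lemma}\label{partial}
Let $G(x,y)$ be a polynomial over $\overline K$ in two sets of variables, homogeneous of positive degree in $y$. Then every component of $\{\nabla_yG=0\}$ has codimension at least $s(G)/2$.
\end{lemma}

\begin{proof}
Let $W$ be a component, of codimension $r$. It is stable under scaling of $y$. So its projection $W_0=\{x\mid(x,0)\in W\}$ is closed and irreducible, of some codimension $r_0\le r$. The fibres $W_x$ over $W_0$ are cones of dimension at least $\dim W-\dim W_0$.

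By Euler's identity, $G$ vanishes on $W$. Hence, at a smooth point of $W$, the vector $\nabla_xG$ annihilates the projection of the tangent space. By generic smoothness, this projection is the tangent space $T_xW_0$ on a dense open subset of $W$. By continuity, $\nabla_xG$ annihilates $T_xW_0$ at every point of $W$ above a smooth point $x$ of $W_0$.

For such $x$, the full gradient of $G$ vanishes at $(x,y)\in W$ as soon as $r_0$ further directional derivatives in $x$ vanish. These are forms of positive degree in $y$. They cut out a nonempty subcone of $W_x$ of dimension at least $\dim W_x-r_0$. Letting $x$ vary, we obtain $s(G)\le r+r_0\le2r$.
\end{proof}

\subsection{The open subset}
For $0\le j<k$, write $u=(u',u'')$, where $u'$ consists of the first $j$ columns. Given $u'$, let $F^{u'}$ be the family of forms $F_a(u',\cdot)$ in $u''$, where $a$ runs over the indices for which the degree $\sum_{i>j}\mu_{a,i}$ is positive.

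\begin{lemma}\label{openset}
There is a dense open subset $U\subseteq X$, defined over $K$, with the following properties.
\begin{enumerate}[(i)]
\item If $u\in\cT(K)$ and $\pi(u)\in U$, then $s(F^{u'})\ge\sigma/4$ for every $0\le j<k$.
\item The dimension of $\pi^{-1}(X\setminus U)$ is less than $k(n-c)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $j=0$, property \emph{(i)} follows from Lemma \ref{geometry}. Fix $1\le j<k$ and $e\ge1$. Let $\gamma$ run over the projective space of coefficient vectors supported on the indices with $\sum_{i>j}\mu_{a,i}=e$. By Lemmas \ref{geometry} and \ref{partial}, the variety
\[\Big\{(u',\gamma,u'')\ \Big|\ \nabla_{u''}\sum_a\gamma_aF_a(u',u'')=0\Big\}\]
has dimension at most $nk-\sigma/2+R$. Consider the $u'$ above which its fibre has dimension greater than $n(k-j)-\sigma/4$. They lie in a closed set of dimension at most $nj-\sigma/4+R$, defined over $K$. Let $W_j$ be the union of these closed sets over all $e$. Then $s(F^{u'})\ge\sigma/4$ whenever $u'\notin W_j$.

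Let $E\subseteq X$ be the closure of the set of all $\pi(u)$ such that $u'\in W_j$ for some $1\le j<k$. Then $\dim E\le nk-\sigma/4+R$. By \eqref{sigmalarge} and \eqref{weights},
\[\dim\pi^{-1}(E)\le nk-\sigma/4+R+k^2<k(n-c)\le\dim\cT.\]
So $U=X\setminus E$ is as required.
\end{proof}

We keep this $U$ for the rest of the paper.

\subsection{Adelic parametrization}
Let $\bK_v$ be $\GL_k(\mathcal{O}_v)$, the orthogonal group or the unitary group, according as $v$ is finite, real or complex, and put $\bK=\prod_v\bK_v$. For finite $v$, let $\cS_v\subseteq\Mat_{n\times k}(K_v)$ consist of the integral matrices whose reduction has rank $k$. For infinite $v$, let it consist of the matrices with orthonormal columns. Every $u\in\Mat_{n\times k}(K_v)$ of rank $k$ lies in $\cS_vg$ for a unique class $g=g(u)\in\bK_v\backslash\GL_k(K_v)$. We have
\[|\det g(u)|_v=\|u\|_v,\qquad g(uh)=g(u)h.\]

The space $\cT(\Ad)$ is the restricted product of the $\cT(K_v)$ with respect to the compact sets $\cT(K_v)\cap\cS_v$. So $u\mapsto g(u)$ defines a proper map from $\cT(\Ad)$ to $\bK\backslash\GL_k(\Ad)$. A point $x=\pi(u)\in X(K)$ then determines a class
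\[[x]=g(u)\in\cL:=\bK\backslash\GL_k(\Ad)/\GL_k(K),\qquad |\det[x]|=H(x).\]
The space $\cL$ classifies Hermitian $\OK$-lattices of rank $k$, and $[x]$ is the class of the lattice $\Lambda_x=x\cap\OK^n$.

For $P>0$, let $z_P\in\GL_k(\Ad)$ be the scalar matrix that equals $P$ at all infinite places and $1$ at all finite places. Then $|\det z_P|=P^{dk}$. Scaling by the $z_P$ gives a decomposition $\cL=\R_{>0}\times\cL^1$, where $\cL^1$ is the subset with $|\det|=1$. We write $[x]=(H(x),\sh(x))$ and call $\sh(x)$ the \emph{shape} of $x$.

Let $\lambda_i(x)$ be the least $\lambda$ such that $\Lambda_x$ contains $i$ vectors of norm at most $\lambda$ that are linearly independent over $K$. Multiplying by an integral basis shows that the $dk$ successive minima of $\Lambda_x$ over $\Z$ are comparable to the $\lambda_i(x)$, each repeated $d$ times. The covolume of $\Lambda_x$ is comparable to $H(x)$ by \cite[Theorem 1]{Schmidt67}. So Minkowski's second theorem gives
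\begin{equation}\label{minkowski}
(\lambda_1(x)\cdots\lambda_k(x))^d\asymp H(x).
\end{equation}
By Mahler's criterion, the shapes of the points with $\lambda_k(x)\le\xi\lambda_1(x)$ lie in a compact subset of $\cL^1$, for each fixed $\xi$.

We now compare measures. Let $\omega$ be the Leray form of $F$ on $\cT$, and let $dg_v=|\det g|_v^{-k}\prod_{i,j}dg_{ij}$ on $\GL_k(K_v)$. Put
\[d\nu=|\Delta_K|^{-\dim\cT/2}\prod_v|\omega|_v,\qquad dg=r_K^{-1}|\Delta_K|^{-k^2/2}\prod_v\epsilon_v^{-1}dg_v.\]
The Tamagawa number of $\GL_k$ is $1$, see \cite[Chapter III]{Weil}. This says that $dg$ induces on $\cL=\R_{>0}\times\cL^1$ the measure $t^{-1}dt\,dm$, where $m$ is a probability measure on $\cL^1$.

\begin{proposition}\label{unfolding}
Let $f\in C(X(\Ad))$ and $\psi\in C_c(\cL)$. There is a function $\Phi\in C_c(\cT(\Ad))$ such that
\[\sum_{\substack{u\in\cT(K)\\\pi(u)=x}}\Phi(uz_P^{-1})=f(x)\,\psi\big(P^{-dk}H(x),\sh(x)\big)\]
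for all $x\in X(K)$ and $P>0$, and such that
\[\int_{\cT(\Ad)}\Phi\,d\nu=\int_{X(\Ad)}f\,d\tau\ \int_{\cL}\psi\cdot t^{n-c-1}\,dt\,dm.\]
\end{proposition}

\begin{proof}
Choose $\varphi\in C_c(\bK\backslash\GL_k(\Ad))$ with $\psi(g)=\sum_{h\in\GL_k(K)}\varphi(gh)$, and put $\Phi(u)=f(\pi(u))\varphi(g(u))$. The first identity holds because $\GL_k(K)$ acts simply transitively on the bases of $x$.

Above a standard chart, write $u=\tilde yh$ with $h\in\GL_k(K_v)$. Then $du=|\det h|_v^{n}\,dh_v\,dy$ and $F(u)=F(\tilde y)\rho(h)$. Hence
\[|\omega|_v=|\det h|_v^{n-c}\,dh_v\,|\omega_y|_v=|\det g|_v^{n-c}\,dg_v\,d\tau_v,\qquad\text{where }g=g(\tilde y)h.\]
Multiplying over all places gives the second identity, since the convergence factors in $\tau$ and $dg$ cancel. It also shows that the product defining $\nu$ converges absolutely.
\end{proof}

\section{Proof of Theorem \ref{main}}

All the input from the circle method is collected in the following lemma, which is proved in Section \ref{sec_proof}. We write $K_p=K\otimes\Q_p$ for $p\le\infty$, and $|\omega|_p=\prod_{v\mid p}|\omega|_v$.

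\begin{lemma}\label{central}
\begin{enumerate}[(i)]
\item Let $\Phi=\prod_{p\le\infty}\Phi_p$ be a function on $\Mat_{n\times k}(\Ad)$ with $\Phi_\infty$ smooth and compactly supported. For finite $p$, assume that $\Phi_p$ is locally constant and supported on the set of integral matrices, and that it is the characteristic function of this set for almost all $p$. Then, as $P\to\infty$,
\[\sum_{u\in\cY(K)}\Phi(uz_P^{-1})=\Big(|\Delta_K|^{-\dim\cT/2}\prod_{p\le\infty}\delta_p(\Phi_p)+o(1)\Big)P^{dk(n-c)}.\]
The factor $\delta_p(\Phi_p)$ depends only on $\Phi_p$, and the product converges absolutely. If the matrices in the support of $\Phi_p$ have rank $k$ at every $v\mid p$, then $\delta_p(\Phi_p)=\int_{\cT(K_p)}\Phi_p\,|\omega|_p$.
\item For all $B>0$ and $\xi\ge1$, we have
\[|\{x\in U(K)\mid H(x)\le B,\ \lambda_k(x)\ge\xi\lambda_1(x)\}|\ll B^{n-c}\xi^{-1/4}.\]
In particular, $N_U(B)\ll B^{n-c}$.
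\end{enumerate}
\end{lemma}

\subsection{Sieving for primitive frames}

\begin{lemma}\label{primitive}
For every $\Phi\in C_c(\cT(\Ad))$, we have
\[\lim_{P\to\infty}P^{-dk(n-c)}\sum_{\substack{u\in\cT(K)\\\pi(u)\in U}}\Phi(uz_P^{-1})=\int_{\cT(\Ad)}\Phi\,d\nu.\]
\end{lemma}

\begin{proof}
The assertion is about weak convergence of positive measures. By the Stone--Weierstrass theorem, it is enough to treat restrictions to $\cT(\Ad)$ of products $\Phi=\prod_{p\le\infty}\Phi_p$ of the following kind. Each $\Phi_p$ is smooth or locally constant, with compact support in the matrices of rank $k$ at all $v\mid p$. For all primes $p>p_0$, it is the characteristic function of $\prod_{v\mid p}\cS_v$. Scaling $u$ by a rational number changes neither side, so we may assume that $\Phi_p$ is supported on integral matrices for every finite $p$.

For $z\ge p_0$, define $\Phi^z$ by replacing $\Phi_p$ with the characteristic function of all integral matrices, for each prime $p>z$. By Lemma \ref{central}\emph{(i)},
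\[\sum_{u\in\cT(K)}\Phi^z(uz_P^{-1})=(C_z+o(1))P^{dk(n-c)},\qquad\text{where }\lim_{z\to\infty}C_z=\int\Phi\,d\nu.\]
An affine variety of dimension $l$ over $K$ has $O(P^{dl})$ integral points of norm $O(P)$. So, by Lemma \ref{openset}\emph{(ii)}, we may restrict this sum to $\pi(u)\in U$.

Suppose that $\Phi^z$ and $\Phi$ differ at $uz_P^{-1}$, and put $x=\pi(u)$. Then $u$ is integral, $|u|\ll P$, and $\|u\|_v<1/z$ at some finite place. Hence $H(x)\ll P^{dk}/z$ and $\lambda_k(x)\ll P$. By \eqref{minkowski}, the lattice $\Lambda_x$ has $O(P^{dk}/H(x))$ vectors of norm $O(P)$. The total difference is therefore
\[\ll\sum_{\substack{x\in U(K)\\H(x)\ll P^{dk}/z}}\Big(\frac{P^{dk}}{H(x)}\Big)^k\ll P^{dk(n-c)}z^{-(n-c-k)},\]
by Lemma \ref{central}\emph{(ii)} and dyadic summation. The implied constants do not depend on $z$, and $n>c+k$. We conclude by letting $P\to\infty$ and then $z\to\infty$.
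\end{proof}

\subsection{Removing the truncation}
Let $f\in C(X(\Ad))$, $h\in C_c(\R_{>0})$ and $\chi\in C_c(\cL^1)$. Proposition \ref{unfolding} and Lemma \ref{primitive}, with $B=P^{dk}$, give
\[\lim_{B\to\infty}\frac1{B^{n-c}}\sum_{x\in U(K)}f(x)\,h\Big(\frac{H(x)}B\Big)\chi(\sh(x))=\int f\,d\tau\int\chi\,dm\int_0^\infty h(t)t^{n-c-1}dt.\]
By approximation from above and below, this remains true when $h$ is the characteristic function of $(\delta,1]$, with $\delta>0$. The points with $H(x)\le\delta B$ contribute $O(\delta^{n-c})$, by Lemma \ref{central}\emph{(ii)}. Letting $\delta\to0$, we find that
\begin{equation}\label{joint}
\lim_{B\to\infty}\frac1{B^{n-c}}\sum_{\substack{x\in U(K)\\H(x)\le B}}f(x)\chi(\sh(x))=\frac1{n-c}\int_{X(\Ad)}f\,d\tau\int_{\cL^1}\chi\,dm.
\end{equation}

Now let $\xi\ge1$. We can choose $\chi\in C_c(\cL^1)$ with $0\le\chi\le1$ and $\int\chi\,dm\ge1-1/\xi$, such that $\chi(\sh(x))=1$ whenever $\lambda_k(x)\le\xi\lambda_1(x)$. By Lemma \ref{central}\emph{(ii)}, replacing $\chi$ by $1$ changes the normalized sum in \eqref{joint} by $O(\xi^{-1/4})$, uniformly in $B$. Letting $\xi\to\infty$ gives \eqref{joint} with $\chi=1$, which is Theorem \ref{main}. It remains to establish Lemma \ref{central}.

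\section{Auxiliary estimates}\label{sec_aux}

We need the circle method for forms of differing degrees, in boxes whose sides have very different lengths, with uniformity in the coefficients. It is essential that the exponent of the coefficient size is independent of the number of variables and of the shape of the box. The descent through the degrees follows the approach of Schmidt \cite{Schmidt85} and of Browning and Heath-Brown \cite{BHB}. For other treatments of unequal sides, see \cite{Schindler,SS,Brandes21}.

In this section, $R$ and $D$ are arbitrary positive integers. A \emph{weight} is a smooth compactly supported function $w$ on $\R^N$. Implied constants, and the meaning of ``$P$ is large'', may depend on $N$, $R$, $D$, on the parameters $L$, $M$, $\varepsilon$ below, and on bounds for the support and the derivatives of $w$. They do not depend on the forms, except in Corollary \ref{count}\emph{(ii)}.

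\subsection{Weyl differencing}

\begin{lemma}\label{weyl}
Let $L\ge1$ and $\varepsilon>0$, let $P$ be large, and let $P^\varepsilon\le Z\le P$. Let $\bG$ consist of $r\le R$ integral forms of the same degree $e\le D$ in $N$ variables, with coefficients bounded by $Z$ and with $s(\bG)\ge2^DL+R$. Let $\phi$ be a real polynomial of degree at most $e$ whose part of degree $e$ is $\sum_a\gamma_aG_a$. If
\[\Big|\sum_{y\in\Z^N}w(y/P)\ee(\phi(y))\Big|\ge P^NZ^{-L},\]
then there is an integer $1\le q\le Z^{2DR}$ with $\|q\gamma_a\|\le Z^{2DR}P^{-e}$ for all $a$.
\end{lemma}

\begin{proof}
Suppose first that $e\ge2$. For $\mathbf y=(y^{(1)},\dots,y^{(e-1)})$, put
\[\Gamma_{a,i}(\mathbf y)=\partial_{y^{(1)}}\cdots\partial_{y^{(e-1)}}\partial_iG_a\qquad(1\le a\le r,\ 1\le i\le N).\]
By partial summation, the sum of $\ee(\phi(y))$ over some box with sides $O(P)$ is $\gg P^NZ^{-L}$. We apply Weyl differencing and Davenport's shrinking lemma \cite[Lemmas 2.1--2.4]{Birch}. These steps are uniform in $\phi$, and the terms of lower degree play no role in them. They show that there are
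\begin{equation}\label{many}
\gg Z^{N(e-1)-2^{e-1}L}(\log P)^{-N}
\end{equation}
integral $\mathbf y$ with
\[|\mathbf y|\le Z,\qquad\Big\|\sum_a\gamma_a\Gamma_{a,i}(\mathbf y)\Big\|\le Z^{e-1}P^{-e}\quad\text{for all }i.\]

The $\mathbf y$ for which the matrix $(\Gamma_{a,i}(\mathbf y))$ has rank less than $r$ form a cone. Its intersection with the diagonal is the union of the sets $\{\nabla\sum_a\beta_aG_a=0\}$ over $\beta\in\mathbb{P}^{r-1}$. So its codimension is at least $s(\bG)-r+1\ge2^DL+1$. As its degree is bounded, it contains $O(Z^{N(e-1)-2^DL-1})$ integral points of norm at most $Z$. This is fewer than \eqref{many}. Hence one of our $\mathbf y$ gives a matrix with a nonzero $r\times r$ minor, of absolute value $q$, say. The entries are $O(Z^e)$, so $q\ll Z^{er}$, and Cramer's rule yields $\|q\gamma_a\|\ll Z^{er-1}P^{-e}$.

If $e=1$, let $(\Gamma_{a,i})$ be the coefficient matrix of $\bG$, which has rank $r$. By Poisson summation, the given sum is
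\[\ll P^N\Big(1+P\max_i\Big\|\sum_a\gamma_a\Gamma_{a,i}\Big\|\Big)^{-L-1}.\]
So the maximum is at most $Z/P$, and Cramer's rule applies as before.
\end{proof}

\subsection{Boxes with unequal sides}
Divide the $N$ variables into blocks $x=(x_1,\dots,x_l)$ with $x_i\in\Z^{N_i}$. Let $\bG$ consist of $r\le R$ integral forms $G_a$, multihomogeneous in these blocks, of multidegrees $\mu_a$ and total degrees $1\le e_a\le D$. Fix a residue class $x^0$ modulo $q_0$, and let $J\ge q_0$ be a bound for the coefficients of $\bG$.

Given $\bP=(P_1,\dots,P_l)$ with all $P_i\ge P$, write $x/\bP=(x_i/P_i)_i$ and $\bP^{\mu}=\prod_iP_i^{\mu_i}$. Put
\[V=\prod_iP_i^{N_i},\qquad\Pi=\prod_a\bP^{\mu_a},\qquad S(\alpha)=\sum_{x\equiv x^0\bmod q_0}w(x/\bP)\,\ee(\alpha\cdot\bG(x)).\]
Let $\fM(Q)$ be the set of $\alpha\in(\R/\Z)^r$ for which there are integers $1\le q\le Q$ and $b_a$ with $|\alpha_a-b_a/q|\le Q\bP^{-\mu_a}$ for all $a$. Its measure is $O(Q^{2R+1}/\Pi)$. Finally, put
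\begin{equation}\label{defA}
A=(6DR)^D.
\end{equation}

\begin{proposition}\label{minor}
Let $L\ge1$ and $\varepsilon>0$, and assume that $s(\bG)\ge2^D(AL+1)+R$. If $P$ is large and $\max\{J^A,P^\varepsilon\}\le Q\le P^{1/8}$, then
\[|S(\alpha)|\le VQ^{-L}\qquad\text{for all }\alpha\notin\fM(Q).\]
\end{proposition}

\begin{proof}
Suppose that $|S(\alpha)|>VQ^{-L}$. Put $Z=Q^{1/A}\ge J$ and $\kappa_e=(6DR)^{D-e}$. We prove the following statement by descending induction on $e$: there are a multiple $q\le Z^{\kappa_e}$ of $q_0$ and integers $b_a$ such that
\begin{equation}\label{induction}
\alpha_a=b_a/q+\beta_a,\qquad|\beta_a|\le Z^{\kappa_e}\bP^{-\mu_a}\qquad\text{whenever }e_a>e.
\end{equation}
For $e=D$ we take $q=q_0$, and the case $e=0$ says that $\alpha\in\fM(Q)$. Assume the statement for some $e\ge1$, and write $\kappa=\kappa_e$. Note that $Z^{6DR\kappa}\le P^{1/8}$. We may assume that some $G_a$ has degree $e$.

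Put $P'=P^{1/2}$ and $t_i^*=P_i/(P'Z^{2\kappa+1})\ge1$. Call $t=(t_1,\dots,t_l)$ admissible if each $t_i$ is a power of $2$ with $1\le t_i\le t_i^*$. For such $t$, write $ty=(t_iy_i)_i$. The sum $S(\alpha)$ is unchanged by the substitution $x\mapsto x+qty$. We average over $y\in\Z^N$ against $w_0(y/P')$, where $w_0\geq0$ is a fixed nonzero weight. The shift in block $i$ is then $O(P_iZ^{-\kappa-1})$. It follows that there is an integral $x$ with $|x_i|\ll P_i$ and
\[\Big|\sum_yw_0(y/P')\,w\big((x+qty)/\bP\big)\,\ee\big(\alpha\cdot\bG(x+qty)\big)\Big|\gg P'^NZ^{-AL}.\]

If $e_a>e$, the factor $\ee(b_aG_a(x+qty)/q)$ does not depend on $y$. Moreover, all derivatives of positive order of $\beta_aG_a(x+qty)$ with respect to $y/P'$ are
\[\ll Z^\kappa\bP^{-\mu_a}\cdot J\bP^{\mu_a}\cdot Z^{-\kappa-1}\le1.\]
So the forms of degree greater than $e$ can be absorbed into a weight in $y/P'$ whose support and derivatives are bounded. The remaining phase has degree at most $e$, and its part of degree $e$ is $\sum_{e_a=e}q^et^{\mu_a}\alpha_aG_a(y)$. We apply Lemma \ref{weyl}, with $P'$ and $AL+1$ in place of $P$ and $L$. For every admissible $t$, it gives an integer $1\le q_t\le Z^{2DR}$ with
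\begin{equation}\label{eacht}
\|q_tq^et^{\mu_a}\alpha_a\|\le\theta:=Z^{2DR}P'^{-e}\qquad\text{whenever }e_a=e.
\end{equation}

Let $q_1$ be the integer obtained for $t=(1,\dots,1)$. For $e_a=e$, write $q^e\alpha_a=b_a'/q_1+\beta_a'$ with $b_a'\in\Z$ and $|\beta_a'|\le\theta$. We claim that $|t^{\mu_a}\beta_a'|\le\theta$ for all admissible $t$. To see this, double the coordinates of $t$ one at a time. After a doubling, we know that $|t^{\mu_a}\beta_a'|\le2^D\theta$. Thus $q^et^{\mu_a}\alpha_a$ is within $2^D\theta$ of $t^{\mu_a}b_a'/q_1$. By \eqref{eacht}, it is also within $\theta$ of a fraction with denominator $q_t$. Since
\[(2^D+1)\theta q_1q_t\le(2^D+1)Z^{6DR}P^{-1/2}<1,\]
the two fractions are equal. This proves the claim.

We now choose $t$ with $t_i>t_i^*/2$ for all $i$, and obtain
\[|\beta_a'|\le2^DZ^{2DR+e(2\kappa+1)}\bP^{-\mu_a}\le Z^{6DR\kappa}\bP^{-\mu_a}.\]
Also $q^eq_1\le Z^{6DR\kappa}$. Hence \eqref{induction} holds for $e-1$, with the denominator $q^eq_1$.
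\end{proof}

\begin{corollary}\label{count}
Let $M\ge1$ and $L=8MRD+8$. Assume that $s(\bG)\ge2^D(AL+1)+R$, that $P$ is large, and that $P\le P_i\le P^M$ for all $i$. Put
\[\mathcal N=\sum_{\substack{x\equiv x^0\bmod q_0\\\bG(x)=0}}w(x/\bP).\]
\begin{enumerate}[(i)]
\item If $\max\{J^A,P^\varepsilon\}\le Q\le P^{1/8}$, then $\mathcal N\ll Q^{2R+1}V/\Pi$.
\item If $\bG$, $w$ and the residue class are fixed, then
\[\mathcal N=\Big(\mathfrak{J}\prod_p\mathfrak{S}_p+o(1)\Big)\frac V\Pi\]
as $P\to\infty$, uniformly in $\bP$. Here the image of the measure $w\,dx$ under $\bG$ has a continuous density, and $\mathfrak J$ is its value at $0$. Moreover,
\[\mathfrak S_p=\lim_{i\to\infty}p^{ir}\operatorname{vol}\{x\in x^0+q_0\Z_p^N\mid\bG(x)\equiv0\bmod p^i\},\]
and the product converges absolutely.
\end{enumerate}
\end{corollary}

\begin{proof}
We have $\mathcal N=\int S(\alpha)\,d\alpha$ and $\Pi\le P^{MRD}$. Outside $\fM(P^{1/8})$, Proposition \ref{minor} gives $|S(\alpha)|\le V/(P\Pi)$. For $Q\le Q'\le P^{1/8}$, the integral of $|S|$ over $\fM(2Q')\setminus\fM(Q')$ is $O(Q'^{2R+1-L}V/\Pi)$. Since $L\ge2R+2$, dyadic summation shows that
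\begin{equation}\label{minorint}
\int_{\alpha\notin\fM(Q)}|S(\alpha)|\,d\alpha\ll\frac{V}{Q\Pi}.
\end{equation}
Together with the trivial bound on $\fM(Q)$, this proves \emph{(i)}.

For \emph{(ii)}, let $\gcd(q,b_1,\dots,b_r)=1$ and $\gamma\in\R^r$. Define
\[E(b/q)=(qq_0)^{-N}\sum_{\substack{x\bmod qq_0\\x\equiv x^0\bmod q_0}}\ee\Big(\frac{b\cdot\bG(x)}q\Big),\qquad I(\gamma)=\int_{\R^N}w(x)\ee(\gamma\cdot\bG(x))\,dx.\]
If $q\le P$ and $\alpha_a=b_a/q+\gamma_a\bP^{-\mu_a}$, comparing the sum over each residue class with an integral gives
\begin{equation}\label{major}
S(\alpha)=VE(b/q)I(\gamma)+O\big(Vq(1+|\gamma|)/P\big).
\end{equation}

Suppose that $Y=\max\{q,|\gamma|\}$ is large, and for the moment take $P$ and all $P_i$ equal to $Y^{L+8}$. Distinct fractions with denominators at most $Y$ differ by at least $Y^{-2}$, so $\alpha\notin\fM(Y/2)$. Proposition \ref{minor} and \eqref{major} then yield
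\[E(b/q)I(\gamma)\ll\max\{q,|\gamma|\}^{-L}.\]
The case $q=1$ shows that $I$ is integrable. The case $\gamma=0$, for a weight with nonzero integral, shows that $\sum_{b/q}E(b/q)$ converges absolutely. By Fourier inversion, $\int I(\gamma)\,d\gamma=\mathfrak J$. By the Chinese remainder theorem and orthogonality, $\sum_{b/q}E(b/q)=\prod_p\mathfrak S_p$.

Return to general $\bP$, and take $Q=P^{1/(8R+8)}$. The arcs of $\fM(Q)$ around distinct fractions are disjoint. We integrate \eqref{major} over them, with total error $O(Q^{2R+3}P^{-1}V/\Pi)$. Adding \eqref{minorint} gives \emph{(ii)}.
\end{proof}

\section{Proof of Lemma \ref{central}}\label{sec_proof}

\subsection{Restriction of scalars}
We use Section \ref{sec_aux} with $R'=dR$ in place of $R$, and with
\[A=(6DR')^D,\qquad\eta=\frac1{32DAR'},\qquad M=\eta^{-k},\qquad L=8MR'D+8.\]
Put $\Theta=6DR'$. Then $M\le\Theta^{k(D+2)}$ and $L\le\Theta^2M$. By \eqref{nlarge} and \eqref{sigmalarge},
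\begin{equation}\label{enough}
2^D(AL+1)+R'\le\Theta^{k(D+2)+2D+3}\le n/8\le\sigma/4.
\end{equation}

Let $0\le j<k$, and let $u'$ be an integral $n\times j$ matrix with $s(F^{u'})\ge\sigma/4$. In terms of our integral basis, $F^{u'}$ becomes a family $\bG$ of at most $R'$ forms over $\Z$, in $k-j$ blocks of $dn$ variables. Each multidegree of $F^{u'}$ is repeated $d$ times, and the coefficients are $O((1+|u'|)^D)$.

Over $\C$, linear changes of the variables and of the forms of each degree turn $\bG$ into the union of the $d$ conjugates of $F^{u'}$, in disjoint sets of variables. For polynomials in disjoint sets of variables, the invariant $s$ of the sum is the sum of the invariants. So $s(\bG)\ge\sigma/4$, and Corollary \ref{count} applies by \eqref{enough}. If the column $u_i$ is given the size $P_i$, then \eqref{weights} shows that
\begin{equation}\label{expected}
V/\Pi=\prod_{i>j}P_i^{d(n-c)}.
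\end{equation}

\subsection{The main term}
We prove part \emph{(i)}. The finite part of $\Phi$ is a linear combination of characteristic functions of residue classes. We apply Corollary \ref{count}\emph{(ii)} with $j=0$, with $w=\Phi_\infty$, and with all $P_i=P$.

Under the identification $K_p=\Q_p^d$, the standard measure is $\prod_{v\mid p}dx_v$ for finite $p$, and $|\Delta_K|^{-1/2}\prod_{v\mid\infty}dx_v$ for $p=\infty$. There are $nk$ variables and $R$ equations over $K$, and $nk-R=\dim\cT$. We thus obtain the stated formula, where $\delta_p(\Phi_p)$ is the density at $0$ of the image of $\Phi_p\,du$ under $F$.

Suppose that $\Phi_p$ is supported on matrices of rank $k$ at every $v\mid p$. Since $F$ is nonsingular, it is a submersion near each of its zeros in this compact support. So the density near $0$ is given by integration over the fibres, and $\delta_p(\Phi_p)=\int_{\cT(K_p)}\Phi_p\,|\omega|_p$.

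\subsection{The contribution of the cusp}
We turn to part \emph{(ii)}. Let $1\le P_1\le\dots\le P_k$ be powers of $2$, and let $N(\bP)$ be the number of $x\in U(K)$ with $P_i/2<\lambda_i(x)\le P_i$ for all $i$. We will show that
\begin{equation}\label{dyadic}
N(\bP)\ll(P_1\cdots P_k)^{d(n-c)}(P_1/P_k)^{1/2}.
\end{equation}
This is trivial if $P_k$ is bounded, so we assume that $P_k$ is large.

Each $x$ counted by $N(\bP)$ has an integral basis $u$ over $K$ with $|u_i|\le P_i$. If $k\geq2$, we may replace $u_k$ by $u_k+tu_1$ for any integer $0\le t\le P_k/P_1$. Hence, for all $k$,
\begin{equation}\label{shear}
N(\bP)\le(P_1/P_k)\,N'(\bP),
\end{equation}
where $N'(\bP)$ is the number of integral $u\in\cT(K)$ with $\pi(u)\in U$ and $|u_i|\le2P_i$ for all $i$.

Let $j$ be the largest index in $\{1,\dots,k-1\}$ with $P_j\le P_{j+1}^\eta$, and let $j=0$ if there is none. Put $P=P_{j+1}$. By the maximality of $j$, we have $P\le P_i\le P^M$ for all $i>j$. In particular, $P$ is large. We majorize the conditions $|u_i|\le2P_i$, for $i>j$, by a fixed nonnegative weight.

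If $j=0$, then Corollary \ref{count}\emph{(ii)} and \eqref{expected} give $N'(\bP)\ll(P_1\cdots P_k)^{d(n-c)}$. So \eqref{dyadic} follows from \eqref{shear}.

Now let $j\ge1$. Since $P_j\le P^\eta$ and $dck\le R'D$, the number of choices for $u'=(u_1,\dots,u_j)$ is
\[\ll\prod_{i\le j}P_i^{dn}\le P^{1/32}\prod_{i\le j}P_i^{d(n-c)}.\]
By Lemma \ref{openset}\emph{(i)}, only those $u'$ with $s(F^{u'})\ge\sigma/4$ contribute to $N'(\bP)$. For each of them, the coefficients of the corresponding family $\bG$ are bounded by $J=P^{2\eta D}$. We apply Corollary \ref{count}\emph{(i)} with $Q=J^A=P^{1/(16R')}$. It shows that the number of choices for $u''$ is
\[\ll Q^{2R'+1}\prod_{i>j}P_i^{d(n-c)}\le P^{3/16}\prod_{i>j}P_i^{d(n-c)},\]
uniformly in $u'$. As $P_k/P_1\ge P^{1-\eta}\ge P^{1/2}$, we obtain
\[N'(\bP)\ll P^{1/4}(P_1\cdots P_k)^{d(n-c)}\le(P_k/P_1)^{1/2}(P_1\cdots P_k)^{d(n-c)}.\]
With \eqref{shear}, this proves \eqref{dyadic} in this case too.

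It remains to sum over $\bP$. There are at most $(b+1)^k$ tuples $\bP$ with $P_1\cdots P_k=2^a$ and $P_k/P_1=2^b$. By \eqref{minkowski}, the points counted in Lemma \ref{central}\emph{(ii)} have $2^{ad}\ll B$ and $2^b\ge\xi/2$. By \eqref{dyadic}, their number is
\[\ll\sum_{2^{ad}\ll B}2^{ad(n-c)}\sum_{2^b\ge\xi/2}(b+1)^k2^{-b/2}\ll B^{n-c}\xi^{-1/4},\]
where $a$ and $b$ run over nonnegative integers. This proves Lemma \ref{central}, and hence Theorem \ref{main}. \qed

\end{document}
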